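# On the $F$-crystals of projective varieties in even degree

Claude

*Autonomous unpublished manuscript*

Let $k$ be an algebraic closure of $\mathbf F_p$ and let $W$ be its ring of Witt vectors. An *$F$-crystal* is a finite free $W$-module $M$ with an injective Frobenius-linear endomorphism $F$. We say that $M$ has *level* $n$ if $p^nM\subset FM$. We call $M$ *$n$-symmetric* if, for every $\lambda$, the Newton slopes $\lambda$ and $n-\lambda$ have the same multiplicity. For a smooth projective variety $X$ over $k$ put
$$H^n(X)=H^n_{\rm cris}(X/W)/{\rm torsion}.$$
This $F$-crystal has level $n$ ([BO], §8) and is $n$-symmetric ([KM]).

One may ask whether there are any further restrictions. For $n=1$ this is the integral form of Manin's problem [Ma], and there are none. Indeed, every $1$-symmetric Newton polygon comes from an abelian variety ([T], [Oo]), and the lattice can then be adjusted by an isogeny. In even degree $n=2m$ there is a further restriction, because the $m$-th power of a hyperplane class has slope $m$. Let $T(m)$ be the $F$-crystal of rank one and slope $m$. Our main result is that, up to direct summands $T(m)$, the two conditions above are the only ones.

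**Theorem A:** *Let $n=2m>0$ and let $M$ be an $F$-crystal. The following conditions are equivalent.*

*(i) $M$ has level $n$ and is $n$-symmetric.*

*(ii) For every sufficiently large $b$ there is a smooth projective variety $X$ over $k$ of dimension $n+1$ with*
$$H^n(X)\simeq M\oplus T(m)^b.$$

There is no hypothesis on $p$, and $M$ need not be self-dual. The implication (ii)$\Rightarrow$(i) follows from the facts just recalled. The converse is proved in section 6.

Theorem A has a numerical consequence. The *Newton vector* of an $F$-crystal $M$ is the decreasing sequence of its slopes. The *Hodge vector* is the decreasing sequence of exponents of the elementary divisors of $FM\subset M$. We write $\le$ for the dominance order.

**Theorem B:** *Let $n=2m>0$. Let $\nu\in\mathbf Q^r$ be the Newton vector of an isocrystal and let $\mu\in\mathbf Z^r$ be decreasing. The following conditions are equivalent.*

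*(i) $\nu$ is $n$-symmetric, the entries of $\mu$ lie in $[0,n]$, and $\nu\le\mu$.*

*(ii) There are $b\geq 0$ and a smooth projective variety $X$ such that the Newton and Hodge vectors of $H^n(X)$ arise from $\nu$ and $\mu$ by inserting $b$ entries equal to $m$.*

Indeed, Kottwitz and Rapoport proved that an isocrystal with Newton vector $\nu$ contains a lattice with Hodge vector $\mu$ whenever $\nu\le\mu$ ([KR], Theorem A). Applying our Theorem A to this lattice gives (i)$\Rightarrow$(ii). The converse follows from the two necessary conditions and Mazur's inequality ([Ka], 1.4.1), since deleting common entries does not affect the dominance order.

We do not control the smallest possible $b$, nor the torsion in the crystalline cohomology of $X$. In particular Theorem B concerns the Hodge vector of the crystal, and not the numbers $\dim H^j(X,\Omega^i_X)$.

The earlier realization theorems for crystals concern special classes of varieties. Vasiu [V] treats integral Manin problems for abelian varieties with additional structure, and Ogus [Og] determines the crystals of supersingular K3 surfaces for $p>3$. For arbitrary varieties the analogous question has been studied for Hodge numbers, see [Sc] and [vD]. In [Sc] one also uses finite quotients of products, and the middle Hodge number is also required to be large.

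The plan of the paper is as follows. In sections 1 and 2 we write a given lattice as a lattice of invariants of a finite group in a tensor product of $n$ Dieudonné modules. On the corresponding abelian variety this group has many other invariants of even degree, and their slopes are in general wrong. In sections 3 and 4 we remove these by letting the abelian variety move over a compact unitary Shimura variety. In degrees $\le n$ only Weil classes and Chern classes survive. The cohomology lattice in the span of the Chern classes need not be a sum of copies of $T(m)$. In section 5 we correct this by making divisor classes divisible by a high power of $p$. Section 6 combines these steps.

**Notation.**

- $n=2m$ a fixed positive even integer
- $L$ the fraction field of $W$, and $\sigma$ its Frobenius automorphism
- $M_L=M\otimes_WL$
- $\mathfrak S_r$ the symmetric group

A *Dieudonné lattice* in an isocrystal is a lattice $V$ with $pV\subset FV\subset V$. Varieties are connected. We fix an embedding $\overline L\to\mathbf C$.

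## 1. Cutting out a lattice

In this section and the next we fix the following data.

(1.1) An isocrystal $N$ with slopes in $[0,1]$, with a decomposition $N=\bigoplus_\tau N_\tau$ into subspaces which are permuted by $F$. The sum over each orbit is assumed isoclinic, and each orbit of slope $0$ or $1$ is assumed to have one element.

(1.2) Lines $U_\tau\subset N_\tau^{\otimes n}$ of symmetric tensors, which are permuted by $F$. We put $U=\bigoplus_\tau U_\tau\subset N^{\otimes n}$.

(1.3) An $F$-stable lattice $M\subset U$ of level $n$.

Consider the complete graph with vertices $1,\dots,n$. Let $D$ be a $\mathbf Q$-vector space with a non-degenerate symmetric tensor $\beta\in D\otimes D$. We place a copy of $D$ at each end of each edge. Let $D_i$ be the tensor product of the $n-1$ copies at the vertex $i$, and let
$$\omega_D\in D_1\otimes\dots\otimes D_n$$
be the product of the tensors $\beta$ over all edges.

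**Proposition 1.1.** *If $\dim D$ is sufficiently large, there is a finite set $\mathcal C$ of $n$-tuples $c=(V_1(c),\dots,V_n(c))$ of Dieudonné lattices $V_i(c)\subset N\otimes D_i$ such that*
$$M=\{u\in U;\ u\otimes\omega_D\in V_1(c)\otimes\dots\otimes V_n(c),\ \forall c\in\mathcal C\}.\tag{1.4}$$

**Proof.** We let $F$ act on dual spaces by $(Fy)(Fx)=\sigma(y(x))$. The duals of Dieudonné lattices are the lattices stable under $F^{-1}$ and $pF$. Put $\Phi_a=F^a$ for $a\le0$ and $\Phi_a=(pF)^a$ for $a\ge0$. For $y\in N^\vee$ the family $(\Phi_ay)_{a\in\mathbf Z}$ is bounded. It tends to $0$ for $|a|\to\infty$ if $y$ vanishes on the parts of $N$ of slope $0$ and $1$.

Fitting's lemma, applied to $F$ and $p^nF^{-1}$, gives
$$M=M_0\oplus M_*\oplus M_n,$$
where the summands have slopes $0$, in $(0,n)$, and $n$ respectively. Choose a basis of $M^\vee$ adapted to this decomposition, whose members $\varphi$ satisfy $F\varphi=\varphi$ in $M_0^\vee$ and $p^nF\varphi=\varphi$ in $M_n^\vee$.

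Let $\varphi$ be one of the basis elements. Since $U_\tau$ is a line, $\varphi|U_\tau$ is the restriction of a pure tensor $y_{1,\tau}\otimes\dots\otimes y_{n,\tau}$ with $y_{i,\tau}\in N_\tau^\vee$. We take all $y_{i,\tau}=0$ if $\varphi|U_\tau=0$. Putting $y_i=\sum_\tau y_{i,\tau}$ we obtain
$$\varphi=(y_1\otimes\dots\otimes y_n)|U.$$
If $\varphi\in M_0^\vee$, the spaces $N_\tau$ and $U_\tau$ involved have $\mathbf Q_p$-structures defined by $F$, for which $\varphi$ is rational. We may then assume $Fy_i=y_i$. Similarly, if $\varphi\in M_n^\vee$, we may assume $pFy_i=y_i$. These choices do not depend on $D$.

Let $f=\dim D$. The isocrystal $D^\vee\otimes L$ has slope $0$, so it has a basis $(e_t)_{t\in\mathbf Z/f}$ with $\sigma e_t=e_{t+1}$. The dual basis with respect to $\beta$ has the same property. On each edge we use the first basis at one end and the second at the other end. Taking tensor products at each vertex gives vectors $e_{i,t}\in D_i^\vee\otimes L$ with $\sigma e_{i,t}=e_{i,t+1}$. The value of $e_{1,t_1}\otimes\dots\otimes e_{n,t_n}$ on $\omega_D$ is $1$ if all $t_i$ are equal, and $0$ otherwise.

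Put $x_i=y_i\otimes e_{i,0}$. We claim that, for $f$ large,
$$\langle\Phi_{a_1}x_1\otimes\dots\otimes\Phi_{a_n}x_n,\ u\otimes\omega_D\rangle\in W,\qquad\forall u\in M,\ \forall a_1,\dots,a_n\in\mathbf Z.\tag{1.5}$$
The left side vanishes unless all $a_i$ are congruent modulo $f$. In that case it equals $\langle\bigotimes_i\Phi_{a_i}y_i,u\rangle$.

If $\varphi$ lies in $M_0^\vee$ or $M_n^\vee$, each $\Phi_{a_i}y_i$ is an integral multiple of $y_i$, and (1.5) is clear. Now let $\varphi\in M_*^\vee$. If all $a_i$ are equal to $a$, the value is
$$\sigma^a\big(\varphi(p^{n\max(a,0)}F^{-a}u)\big),$$
which is integral because $M$ has level $n$. If the $a_i$ are congruent but not all equal, then $|a_i|\ge f/2$ for some $i$. For large $f$ the factor $\Phi_{a_i}y_i$ is then as small as we like, while the other factors are bounded. This proves (1.5).

The $W$-span of the $\Phi_ax_i$ is bounded and stable under $F^{-1}$ and $pF$. Add to it a small lattice which is stable under these operators. We obtain lattices $P_i$ such that $P_1\otimes\dots\otimes P_n$ is still integral on $M\otimes\omega_D$. Let $V_i(\varphi)$ be the dual of $P_i$. Then $M\otimes\omega_D\subset\bigotimes_iV_i(\varphi)$. Conversely, $u\otimes\omega_D\in\bigotimes_iV_i(\varphi)$ implies $\varphi(u)\in W$, as one sees by pairing with $x_1\otimes\dots\otimes x_n$. Letting $\varphi$ run through the basis gives (1.4). $\square$

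## 2. Making the lattices invariant

We now replace the set $\mathcal C$ by a single tuple which is stable under a large finite group. For vector spaces $Y$ and $R=R_1\oplus\dots\oplus R_n$, we regard $\bigotimes_i(Y\otimes R_i)$ as the summand of multidegree $(1,\dots,1)$ of $\bigwedge^n(Y\otimes R)$.

**Proposition 2.1.** *There exist a finite group $G_0$, a rational representation $R=R_1\oplus\dots\oplus R_n$ of $G_0$ whose summands are permuted by $G_0$, a tensor $0\neq\omega\in\bigotimes_iR_i$, and Dieudonné lattices $V_i\subset N\otimes R_i$, with the following properties.*

*(i) For every $L$-vector space $Y$, the $G_0$-invariants in $\bigotimes_i(Y\otimes R_i)$ are the elements $t\otimes\omega$ with $t\in Y^{\otimes n}$ symmetric.*

*(ii) The lattice $\bigoplus_iV_i$ is $G_0$-stable.*

*(iii) $M=\{u\in U;\ u\otimes\omega\in V_1\otimes\dots\otimes V_n\}$.*

We use the following property of the standard representation of a symmetric group.

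**Lemma 2.2.** *Let $r=p^{2e}$ with $e\ge1$, and let $\Theta=\{x\in\mathbf Q^r;\ \sum x_i=0\}$ with its usual scalar product. There is a unimodular lattice $\Lambda\subset\Theta\otimes\mathbf Q_p$, with an orthogonal decomposition $\Lambda=\Lambda^0\oplus\Lambda^1$ into non-zero summands, such that*
$$g\Lambda^j\subset\Lambda^j+p^e\Lambda,\qquad\forall g\in\mathfrak S_r,\ j=0,1.$$

**Proof.** Let $\Lambda'$ be the lattice of vectors with coordinates in $\mathbf Z_p$, and let $\Lambda^0\subset\Lambda'$ be defined by $x_1=0$. Put
$$v=(1,0,\dots,0)-r^{-1}(1,\dots,1),\qquad\Lambda^1=\mathbf Z_p\,p^ev.$$
The lattices $\Lambda^0$ and $\Lambda^1$ are orthogonal, and both have determinant $r-1$, a unit. The first coordinate of $rv$ is also $r-1$, hence $\Lambda'=\Lambda^0\oplus p^e\Lambda^1$. The assertion follows from $g\Lambda^0\subset\Lambda'$ and $gv-v\in\Lambda'$. $\square$

**Proof of Proposition 2.1.** Apply Proposition 1.1 to the standard representation $D$ of $\mathfrak S_{f+1}$, for large $f$. Let $\mathcal E$ be the set of edges, and put
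$$\Sigma=\{(\eta,\pi)\in\{\pm1\}^n\rtimes\mathfrak S_n;\ \textstyle\prod_i\eta_i={\rm sgn}\,\pi\},\qquad\Gamma=\mathfrak S_{f+1}^{\mathcal E}\rtimes\Sigma.$$
The group $\Gamma$ acts on $\bigoplus_iD_i$. The factor indexed by an edge acts at both ends of that edge, $\pi$ relabels the vertices, and $\eta_i$ acts on $D_i$ as a scalar.

Since $D$ is absolutely irreducible, the invariants of $\mathfrak S_{f+1}^{\mathcal E}$ in $\bigotimes_i(Y\otimes D_i)$ are $Y^{\otimes n}\otimes\omega_D$. On this space $\Sigma$ acts by permuting the factors of $Y^{\otimes n}$, because $\prod\eta_i$ cancels the sign coming from the exterior power. In particular $\Gamma$ fixes $U\otimes\omega_D$ pointwise. We may therefore add all $\Gamma$-translates to $\mathcal C$ without affecting (1.4). Now $\Gamma$ acts on $\mathcal C$.

Put $V_i(\infty)=p^{-a}\sum_cV_i(c)$. We choose $a\ge 0$ so large that
$$M\otimes\omega_D\subset V_1(c_1)\otimes\dots\otimes V_n(c_n)\tag{2.1}$$
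whenever $c_1,\dots,c_n\in\mathcal C\cup\{\infty\}$ and at least one $c_i$ is $\infty$. Next choose $e\geq 1$ with $p^eV_i(\infty)\subset V_i(c)$ for all $i$ and $c$. Let $r$, $\Theta$, $\Lambda$ be as in Lemma 2.2, and put
$$D'=\Theta^{\otimes\mathcal C},\qquad R_i=D_i\otimes D'_i,\qquad\omega=\omega_D\otimes\omega_{D'},\qquad G_0=\mathfrak S_r^{\mathcal E\times\mathcal C}\rtimes\Gamma.$$
Here $\Gamma$ acts on the $D_i'$ by relabelling the tensor factors, through its actions on the graph and on $\mathcal C$. The invariants of $\mathfrak S_r^{\mathcal E\times\mathcal C}$ in $\bigotimes_iD_i'$ form the line spanned by $\omega_{D'}$, and $\Gamma$ fixes $\omega_{D'}$. This proves (i).

The lattice $\Lambda^{\otimes\mathcal C}$ is the orthogonal sum of unimodular lattices indexed by the subsets of $\mathcal C$; the subset records the factors in which $\Lambda^1$ is taken. Hence the tensor product lattice in $D_i'\otimes\mathbf Q_p$ is a direct sum $\bigoplus_s\Lambda_{i,s}$, where $s$ runs through the labellings of the edges at $i$ by subsets of $\mathcal C$.

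Put $V_i(s)=V_i(c)$ if all these labels are equal to the same singleton $\{c\}$. Put $V_i(s)=V_i(\infty)$ otherwise. We define
$$V_i=\bigoplus_sV_i(s)\otimes_{\mathbf Z_p}\Lambda_{i,s}.$$
This definition is $\Gamma$-equivariant. By Lemma 2.2, the group $\mathfrak S_r^{\mathcal E\times\mathcal C}$ acts on $\bigoplus_s\Lambda_{i,s}$ by matrices whose off-diagonal blocks are divisible by $p^e$. Since $p^eV_i(s)\subset V_i(s')$ for all $s,s'$, we obtain (ii).

Finally, $\omega_{D'}$ is a sum of primitive vectors of the lattices $\bigotimes_i\Lambda_{i,s}$, one for each labelling $s$ of the whole graph. Therefore $u\otimes\omega$ lies in $\bigotimes_iV_i$ if and only if $u\otimes\omega_D$ lies in $\bigotimes_iV_i(s)$ for every $s$. The constant labellings by singletons give the conditions in (1.4). For any other labelling some $V_i(s)$ is $V_i(\infty)$, and by (2.1) the condition holds for all $u\in M$. This proves (iii). $\square$

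## 3. A family of abelian varieties

Let $\lambda_1,\dots,\lambda_t\in[0,n]$ be rational numbers, $t\ge1$. Write $\lambda_j=a_j/d_j$ in lowest terms. By weak approximation there is a totally real field $K^+$ with
$$K^+\otimes\mathbf Q_p=\mathbf Q_{p^{d_1}}\times\dots\times\mathbf Q_{p^{d_t}}\times\mathbf Q_p^{\,n+1}.\tag{3.1}$$
There is also a totally real extension of $K^+$ of degree $n$ in which all primes above $p$ are inert. Let $K\subset K'$ be the composita of these two fields with an imaginary quadratic field in which $p$ splits.

Choose a prime $\ell>n$, different from $p$ and unramified in $K'$. Let $\zeta$ be a primitive $\ell$-th root of unity, and put
$$E=K\otimes\mathbf Q(\zeta),\qquad E'=K'\otimes\mathbf Q(\zeta),\qquad\Delta={\rm Gal}(\mathbf Q(\zeta)/\mathbf Q).$$
Then $E$ and $E'$ are CM fields, unramified at $p$. Let $E^+$ be the maximal real subfield of $E$, and let $E^1=\{x\in E;\ x\bar x=1\}$.

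The complex embeddings of all these fields are identified with their embeddings into $L$. We call an embedding, or a prime above $p$, *active* if it belongs to one of the first $t$ factors of (3.1), and *passive* otherwise. Let $v_j,\bar v_j$ be the primes of $K$ above the $j$-th factor.

We choose a CM type $\Psi$ of $K'$ as follows. Of the $nd_j$ embeddings inducing $v_j$, it contains exactly $a_j$. For each pair of conjugate passive primes of $K$, it contains all embeddings inducing one member of the pair.

Choose a diagonal hermitian form on $K^n$, of signature $(n,0)$ at the active real places of $K^+$ and $(m,m)$ at the passive ones. Choose a totally imaginary $\delta\in K'$ whose imaginary part is positive on $\Psi$. We may assume that $\delta$ and the diagonal entries are integral and prime to $p$. We extend the form to $E^n$ and $E'^n$, and equip $E'^n$ with the symplectic form
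$$\psi={\rm Tr}_{E'/\mathbf Q}\big(\delta\langle\ ,\ \rangle\big).$$
Let $\mathbf G\subset{\rm GSp}(E'^n,\psi)$ be generated by the group
$$\mathbf G'=R_{E^+/\mathbf Q}\,{\rm SU}(E^n)$$
and the torus $\{x\in E'^\times;\ x\bar x\in\mathbf Q^\times\}$.

The space $E'^n\otimes\mathbf R$ is a sum of copies of $\mathbf C^n$, indexed by the embeddings of $E'$ which restrict to an element of $\Psi$. For $z\in\mathbf C^\times$, let $h(z)$ act as $z$ on the positive basis vectors and as $\bar z$ on the negative ones.

At an active place $h(z)$ is a scalar. At the passive places $\Psi$ is induced from $K$, so that there $h(z)$ is $|z|$ times an element of ${\rm SU}(m,m)$. Hence $h$ factors through $\mathbf G_{\mathbf R}$. It is polarized by $\pm\psi$ and defines a Shimura datum of Hodge type. This use of an auxiliary CM type at the compact places goes back to Shimura, comp. [D], §6. Let $\mathfrak X$ be the $\mathbf G'(\mathbf R)$-orbit of $h$.

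**Proposition 3.1.** *There are a smooth projective $W$-scheme $\mathcal S$ with geometrically connected fibres, and an abelian scheme $\mathcal B$ over $\mathcal S$ with an action of $O_{E'}$, with the following properties.*

*(i) $\mathcal S(\mathbf C)=\Pi\backslash\mathfrak X$ for a torsion-free arithmetic subgroup $\Pi$ of $\mathbf G'(\mathbf Q)$, and $\mathcal B(\mathbf C)$ is the family of complex tori with lattice $O_{E'}^n$.*

*(ii) The group $\Delta$ acts on the special fibre $B\to S$, semi-linearly with respect to $O_{E'}$, and has a fixed point $s\in S(k)$.*

**Proof.** The primes of $E^+$ above $p$ split in $E$, and $E'$ is unramified at $p$. Hence $\mathbf G$ is unramified at $p$, and the stabilizer of $O_{E'}^n\otimes\mathbf Z_p$ is hyperspecial. Away from $p$ we take a sufficiently small principal congruence subgroup.

For a Shimura variety of Hodge type with hyperspecial level, the normalization of the Siegel moduli scheme in it is smooth ([Ki]; for $p=2$, [KMP]). It is projective if the adjoint group is anisotropic over $\mathbf Q$ ([MP]). This holds here because the hermitian form is definite at some place. We base change to $W$ and take for $\mathcal S$ the component containing $h$. Arithmetic subgroups of $\mathbf G/\mathbf G'$ are finite, so for small level $\Pi$ lies in $\mathbf G'$. This gives (i).

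The group $\Delta$ acts on $O_{E'}^n$. It preserves $\psi$, normalizes $\mathbf G$ and $\Pi$, and fixes $h$. Hence it acts on the polarized family over $\mathbf C$, with a fixed point in the base. The action is defined over the fraction field of a finite extension $W'$ of $W$. The scheme $\mathcal S_{W'}$ is normal, and finite over the moduli stack of polarized abelian varieties. It is therefore the normalization of this stack in its generic fibre, so the action extends to $\mathcal B_{W'}\to\mathcal S_{W'}$. The fixed locus is non-empty and proper over $W'$, hence meets $S$. $\square$

Call a crystal on $S$ *locally constant* if it is the twist of a finite free $W$-module $V$ by an action of $\pi_1(S,s)$ which has open kernel modulo each power of $p$. The finite étale covers of $S$ are smooth and proper, so the module of global sections of such a crystal is $V^{\pi_1(S,s)}$. In particular:

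(3.2) *A global section of the isocrystal attached to a locally constant crystal is integral as soon as its value at $s$ is integral.*

The Dieudonné crystal of $B$ decomposes according to the primes of $K$ above $p$.

**Lemma 3.2.** *The active part of the Dieudonné crystal of $B$ is locally constant. More precisely, it is the twist of its fibre at $s$ by a continuous action of $\pi_1(S,s)$ commuting with $F$. The part of this fibre belonging to $v_j$, resp. $\bar v_j$, is isoclinic of slope $\lambda_j/n$, resp. $1-\lambda_j/n$.*

**Proof.** Decompose the active part according to the embeddings of $E'$. On a summand the Hodge filtration is everything if the embedding lies over $\Psi$, and is zero otherwise. Hence $F$ is $p$ times an isomorphism on the summands of the first kind, and an isomorphism on the others.

Dividing $F$ by $p$ on the summands of the first kind gives a unit-root $F$-crystal with an action of $O_{E'}$. By the equivalence between unit-root crystals and $p$-adic representations of $\pi_1$ ([C]), it comes from an étale local system of $O_{E'}\otimes\mathbf Z_p$-modules. The two Frobenius operators differ by a constant element of $O_{E'}\otimes W$. This proves the first assertion.

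The part belonging to a prime of $E'$ is isoclinic. Its slope is the proportion of the embeddings inducing this prime which lie over $\Psi$. Above $v_j$ this proportion is $a_j/(nd_j)$. $\square$

## 4. The cohomology of the family

In this section $S$ may be replaced by any connected finite étale cover. Such a cover lifts to $\mathcal S$, and has the effect of replacing $\Pi$ by a subgroup of finite index.

Let $\mathcal D=\bigoplus_{\tau:E\to L}\mathcal D_\tau$ be the Dieudonné isocrystal of $B$. Let $R$ be a finite-dimensional $\mathbf Q$-vector space, and let $A$ be an abelian scheme over $S$ in the isogeny class $B\otimes R^\vee$. Its isocrystal is $\mathcal D\otimes R$. The eigenvalues of multiplication by integers split the Leray spectral sequence:
$$H^i(A)_L=\bigoplus_{a+b=i}H^a\big(S,\textstyle\bigwedge^b(\mathcal D\otimes R)\big).\tag{4.1}$$
This space depends only on the isogeny class, and $E^\times$ acts on it.

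We call a line bundle on $A$ *hermitian* if its class lies in
$$\mathcal H=H^0\big(S,\textstyle\bigwedge^2(\mathcal D\otimes R)\big)^{E^1}.$$
Let $P^*(A)\subset H^*(A)_L$ be the algebra generated by the classes of hermitian line bundles and the Chern classes of vector bundles on $S$. We also introduce the space of Weil classes (comp. [W]),
$$\mathcal W(A)=\bigoplus_\tau H^0\big(S,\textstyle\bigwedge^n(\mathcal D_\tau\otimes R)\big).$$
The group $E^1$ acts trivially on $P^*(A)$, and through the non-trivial characters $\tau^n$ on $\mathcal W(A)$.

**Proposition 4.1.** *(i) $H^i(A)_L=P^i(A)$ for $i<n$, and $H^n(A)_L=P^n(A)\oplus\mathcal W(A)$.*

*(ii) The symmetric tensors in $H^0(S,\mathcal D_\tau^{\otimes n})$ form a line $\tilde U_\tau$.*

*(iii) The sum of the $\tilde U_\tau$ over the passive $\tau$ is isoclinic of slope $m$.*

**Proof.** We may assume that $A$ is a power of $B$. It then lifts to $W$, so its cohomology can be computed over $\mathbf C$.

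*Step 1. The cohomology of $\Pi$.* Let $Y$ be a finite-dimensional complex representation of the connected group $\mathbf G'(\mathbf R)$. By Matsushima's formula ([BW], Chap. VII), $H^a(\Pi,Y)$ is the sum of the relative Lie algebra cohomology groups $H^a(\mathfrak g,\mathfrak k;\pi\otimes Y)$, over the irreducible summands $\pi$ of $L^2(\Pi\backslash\mathbf G'(\mathbf R))$.

By strong approximation, the product of $\Pi$ with any non-compact simple factor is dense in $\mathbf G'(\mathbf R)$. Hence a non-trivial $\pi$ is infinite-dimensional on each non-compact factor, and no such factor contributes cohomology in degree $0$. There are at least $n+1$ non-compact factors. By the Künneth formula, only the trivial representation contributes for $a\le n$. Thus
$$H^a(\Pi,Y)=H^a(\mathfrak g,\mathfrak k;\mathbf C)\otimes Y^{\mathbf G'},\qquad a\le n.\tag{4.2}$$
The first factor is the cohomology of the compact dual of $\mathfrak X$, a product of Grassmannians. Its image in the cohomology of $\mathcal S(\mathbf C)$ is generated by the Chern classes of the $E'$-eigenspaces of the Hodge bundle. These are vector bundles on $\mathcal S$.

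*Step 2. The invariants.* The local system corresponding to $\mathcal D_\tau$ is $Y_\tau\otimes Z_\tau$, with both factors of dimension $n$. Here $Y_{\bar\tau}=Y_\tau^\vee$. The group $\mathbf G'_{\mathbf C}$ is the product of the ${\rm SL}(Y_\tau)$ over the pairs $\{\tau,\bar\tau\}$, and it acts trivially on $Z_\tau$.

By Cauchy's formula, the invariants in ${\rm Sym}^n(Y_\tau\otimes Z_\tau)$ form the line $\bigwedge^nY_\tau\otimes\bigwedge^nZ_\tau$. This proves (ii).

By the first fundamental theorem for ${\rm SL}_n$, an invariant tensor of degree at most $n$ is a combination of products of contractions $Y_\tau\otimes Y_{\bar\tau}$ and, in degree $n$, of determinants. Together with (4.1) and (4.2) this proves (i), provided that $\mathcal H$ is spanned by classes of line bundles.

*Step 3. Slopes.* At the passive places $h(z)$ lies in $|z|\cdot{\rm SU}(m,m)$. Hence the passive part of $\mathcal H$ has Hodge type $(1,1)$, and the space in (iii) has Hodge type $(m,m)$.

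Both spaces are cut out of the cohomology of a power of $\mathcal B$ by $\mathbf Q_p$-linear combinations of endomorphisms. By the crystalline comparison theorem [F] they are weakly admissible filtered isocrystals. Their filtrations have a single jump, so they are isoclinic of slope $1$ and $m$ respectively. This proves (iii).

The active part of $\mathcal H$ lies in a sum of tensor products of isocrystals of slopes $\lambda_j/n$ and $1-\lambda_j/n$. Thus all of $\mathcal H$ is isoclinic of slope $1$.

*Step 4. Divisors.* Descend $A\to S$ and its endomorphisms to a finite field $\mathbf F_q$. The space $\mathcal H$ is the part of $H^2(A)_L$ on which $E^\times$ acts through the characters $\tau\bar\tau$. It is therefore cut out by a $\mathbf Q$-linear combination of endomorphisms of $A$, which also cuts out the $\ell$-adic analogue $\mathcal H_\ell$.

By [KM], Frobenius has the same characteristic polynomial on $\mathcal H$ and $\mathcal H_\ell$, and this polynomial is rational. Its roots are Weil numbers of weight $2$. By Step 3 they have the same valuation as $q$ at every place above $p$. Hence they are $q$ times roots of unity.

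Frobenius is semisimple on $\mathcal H_\ell$, since this space embeds in the cohomology of a fibre of $A$. After enlarging $q$, it therefore acts trivially on $\mathcal H_\ell(1)$. Tate's conjecture on homomorphisms of abelian varieties holds over $\mathbf F_q(S)$ (Zarhin, Mori; see [Z]). Hence $\mathcal H_\ell(1)$ is spanned by the classes of symmetric homomorphisms $\alpha:A\to A^\vee$ which are fixed by $E^1$.

These homomorphisms thus span a $\mathbf Q$-vector space of dimension $\dim\mathcal H$. The crystalline classes of a basis are independent over $\mathbf Q_p$, as one sees on a fibre. They satisfy $Fx=px$, so they are independent over $L$. The pull-backs of the Poincaré bundle under the maps $(1,\alpha)$ are therefore hermitian line bundles whose classes span $\mathcal H$. $\square$

## 5. Complete intersections

We need a weak Lefschetz theorem in which the ambient variety may be singular. We say that a map of complexes is *$e$-connected* if its cone has no cohomology in degrees $<e$. Such a map is an isomorphism on cohomology in degrees $<e$. A map of perfect complexes of $W$-modules is $e$-connected if its derived reduction modulo $p$ is.

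**Lemma 5.1.** *Let $Q$ be a projective variety with an ample bundle $\mathcal O(1)$. Let $Q^\circ$ be a smooth open subset whose complement is empty or has codimension $\ge e+2$. Assume that each $\Omega^j_{Q^\circ}$ has a finite filtration whose graded pieces have finite right resolutions by vector bundles which extend to maximal Cohen–Macaulay sheaves on $Q$.*

*Let $d$ be sufficiently large. Let $Y\subset Q^\circ$ be smooth of dimension $e$, and cut out in $Q$ by $\dim Q-e$ sections of $\mathcal O(d)$. Then $R\Gamma_{\rm dR}(Q^\circ)\to R\Gamma_{\rm dR}(Y)$ is $e$-connected.*

**Proof.** Let $\mathcal F$ be one of the finitely many Cohen–Macaulay sheaves involved. For large $d$ we have $H^i(Q,\mathcal F(-ad))=0$ for all $i<\dim Q$ and $a\ge1$. Moreover, $R\Gamma(Q,\mathcal F)\to R\Gamma(Q^\circ,\mathcal F)$ is $(e+1)$-connected, by the vanishing of local cohomology below the depth. The Koszul complex now gives two statements:

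a) $R\Gamma(Q^\circ,\mathcal F)\to R\Gamma(Y,\mathcal F|Y)$ is $e$-connected.

b) $H^i(Y,\mathcal F(-ad)|Y)=0$ for $i<e$ and $a\ge1$.

Both statements pass to extensions and to bundles with a finite right resolution by such $\mathcal F$. So they hold for $\Omega^j_{Q^\circ}$.

The conormal sequence gives a left resolution of $\Omega^j_Y$ of length $j$. Its term in degree $0$ is $\Omega^j_{Q^\circ}|Y$, and its term in degree $-a$ is a sum of copies of $\Omega^{j-a}_{Q^\circ}(-ad)|Y$. Hence $R\Gamma(Q^\circ,\Omega^j)\to R\Gamma(Y,\Omega^j_Y)$ is $(e-j)$-connected. The lemma follows by using the Hodge filtration. $\square$

The first application is the construction of Godeaux and Serre [Se]. If a finite group $G$ acts on $Z$, we write $H^*_G(Z)$ for the cohomology of $R\Gamma(G,R\Gamma_{\rm cris}(Z/W))$ modulo torsion. Thus $H^*_G(Z)_L=H^*(Z)_L^G$.

**Lemma 5.2.** *Let a finite group $G$ act on a smooth projective variety $Z$. There is a smooth projective variety $X$ such that, in degrees $\le n$,*
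$$H^*(X)=H^*_G(Z)[y].$$
*Here $y$ is a polynomial variable, realized by the class of a line bundle. In these degrees the Chern classes of a $G$-equivariant vector bundle on $Z$ are those of a vector bundle on $X$.*

**Proof.** Let $\mathbf P$ be the projective space of a large multiple of the regular representation of $G$. The locus in $Z\times\mathbf P$ where $G$ does not act freely has large codimension. By Bertini's theorem, a general complete intersection $X$ of high degree and dimension $n+1$ in $(Z\times\mathbf P)/G$ is smooth and avoids the image of this locus.

Its inverse image $Y\subset Z\times\mathbf P$ is an étale $G$-torsor over $X$. By Lemma 5.1, the restriction map from $Z\times\mathbf P$ to $Y$ is $(n+1)$-connected in crystalline cohomology. It remains so after applying $R\Gamma(G,-)$. The assertions follow from étale descent and the projective bundle formula. $\square$

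The second application makes a divisor class divisible, and adds nothing else to the lattice apart from a free variable. It amounts to approximating a gerbe of roots of a line bundle by a projective variety. For classifying stacks of finite group schemes, approximations of this kind are constructed in [ABM].

**Proposition 5.3.** *Let $Z$ be a smooth projective variety, $x$ the class of a line bundle $\mathcal L$ on $Z$, and $q$ a power of $p$. There is a smooth projective variety $Z'$ of dimension $n+1$, with a morphism $Z'\to Z$, such that, in degrees $\le n$,*
$$H^*(Z')=H^*(Z)[x/q,\,y]\subset H^*(Z)_L[y].$$
*Here $y$ is a polynomial variable, realized by the class of a line bundle.*

**Proof.** Fix $r\ge n+2$ and put $Z_1=Z\times\mathbf P^r\times\mathbf P^r$. Let $y,y'$ be the two hyperplane classes. The line bundle $\mathcal M=\mathcal L^{-1}\boxtimes\mathcal O(q,-q)$ has class
$$\xi=q(y-y')-x.$$
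Let $\kappa$ be a power of $p$ which kills the torsion in $H^*_{\rm cris}(Z_1/W)$. Let
$$\pi:Q^\circ={\rm Spec}\bigoplus_{a\in\mathbf Z}\mathcal M^{\kappa a}\longrightarrow Z_1$$
be the $\mathbf G_m$-torsor attached to $\mathcal M^\kappa$. It is an open subset of the projective variety
$$Q={\rm Proj}_Z\bigoplus_{a,b\ge0}\mathcal L^{-\kappa a}\otimes{\rm Sym}^{q\kappa a}(k^{r+1})\otimes{\rm Sym}^{q\kappa b}(k^{r+1}),$$
where the grading is by $a+b$. The complement of $Q^\circ$ has codimension $r+1$.

We check the hypothesis of Lemma 5.1. Locally over $Z$, the variety $Q$ is $Z\times(\mathbf P^{2r+1}/\mu_{q\kappa})$, where $\mu_{q\kappa}$ scales the first $r+1$ coordinates. The direct image of $\pi^*\mathcal O(a,b)$ on $Q$ is then a weight summand of the direct image of $\mathcal O(a+b)$ under the finite quotient map. So it is maximal Cohen–Macaulay. The same holds after tensoring with a vector bundle on $Z$. Now $\Omega^j_{Q^\circ}$ is an extension of $\pi^*\Omega^{j-1}_{Z_1}$ by $\pi^*\Omega^j_{Z_1}$, and the Euler sequences on the two projective spaces give the required right resolutions.

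Let $Z'\subset Q^\circ$ be a general complete intersection in $Q$ of high degree and dimension $n+1$. It is smooth and projective, and Lemma 5.1 applies to it.

The complex $\pi_*\Omega^\bullet_{Q^\circ}$ is graded by the weights of $\mathbf G_m$. The terms of weight $a$ are extensions of bundles $\Omega^j_{Z_1}\otimes\mathcal M^{\kappa a}$. If $a\ne0$, the twist is negative on one of the two projective spaces, so these bundles have no cohomology in degrees $<r$. Hence the map from the weight zero part to $R\Gamma_{\rm dR}(Z')$ is $(n+1)$-connected.

We lift the weight zero part to $W$ by means of the de Rham–Witt complex [I]. Let $\mathcal K_\kappa$ be the complex on $Z_1$ which is locally
$$W\Omega^\bullet_{Z_1}\oplus W\Omega^\bullet_{Z_1}\cdot d\log[z],$$
where $z$ is a local generator of $\mathcal M^\kappa$. The gluing is given by $d\log[gz]=d\log[g]+d\log[z]$. There is an exact sequence
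$$0\to W\Omega^\bullet_{Z_1}\to\mathcal K_\kappa\to W\Omega^\bullet_{Z_1}[-1]\to0,\tag{5.1}$$
whose connecting map is multiplication by $\pm\kappa\xi$.

By (5.1), the derived reduction of $\mathcal K_\kappa$ modulo $p$ is the weight zero part of $\pi_*\Omega^\bullet_{Q^\circ}$. The natural map $R\Gamma(Z_1,\mathcal K_\kappa)\to R\Gamma_{\rm cris}(Z'/W)$ is therefore $(n+1)$-connected.

Let $i\le n$. Multiplication by $\xi$ is injective on $H^{i-1}(Z_1)_L$. By (5.1), $H^i(Z')_L$ is therefore the degree $i$ part of
$$H^*(Z_1)_L/(\xi)=H^*(Z)_L[y],$$
the equality being understood in degrees $\le n$. It remains to show that $H^i(Z_1)\to H^i(Z')$ is surjective.

Let $\mathcal K_1$ be the analogous complex for $\mathcal M$. There is a map $\mathcal K_\kappa\to\mathcal K_1$ which is the identity on the left term of (5.1) and multiplication by $\kappa$ on the right term. It is an isomorphism on rational cohomology.

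Let $\alpha\in H^i(Z_1,\mathcal K_\kappa)$. Its image in $H^{i-1}_{\rm cris}(Z_1/W)$ is killed by $\kappa\xi$. It is therefore torsion, and so it is killed by $\kappa$. Hence the image of $\alpha$ in $H^i(Z_1,\mathcal K_1)$ comes from $H^i_{\rm cris}(Z_1/W)$. It follows that $\alpha$ itself does, up to torsion. $\square$

## 6. Proof of Theorem A

Let $M$ be $n$-symmetric of level $n$. After adding copies of $T(m)$, we may assume that $M\ne0$ and that the slope $m$ has even multiplicity. Then $M_L$ is a sum of pairs of simple isocrystals of slopes $\lambda_j$ and $n-\lambda_j$, for $j=1,\dots,t$. We apply section 3 to these numbers.

*Step 1. The data (1.1)–(1.3).* The group $\Delta$ acts on the fibre $\mathcal D_s$, semi-linearly with respect to $\mathbf Q(\zeta)$. By Galois descent,
$$\mathcal D_s=\Big(\bigoplus_{\tau:K\to L}N_\tau\Big)\otimes_{\mathbf Q}\mathbf Q(\zeta),$$
where $\Delta$ acts only on the last factor.

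For $\iota:\mathbf Q(\zeta)\to L$ let $e_\iota$ be the corresponding idempotent of $L\otimes\mathbf Q(\zeta)$. These idempotents form a basis of $W\otimes\mathbf Z[\zeta]$, because $\ell\ne p$. The embeddings of $E$ are the pairs $(\tau,\iota)$.

We identify global sections of isocrystals with their values at $s$. The group $\Delta$ permutes the lines of Proposition 4.1 (ii). Hence
$$\tilde U_{(\tau,\iota)}=U_\tau\otimes e_\iota^{\otimes n}$$
for lines $U_\tau\subset N_\tau^{\otimes n}$ of symmetric tensors which do not depend on $\iota$. These lines are permuted by $F$.

Let $N$, resp. $U$, be the sum of the $N_\tau$, resp. $U_\tau$, over the active $\tau$. By Lemma 3.2, conditions (1.1) and (1.2) hold; note that $d_j=1$ if $\lambda_j$ is $0$ or $n$. The parts of $U$ belonging to $v_j$ and $\bar v_j$ have dimension $d_j$ and slopes $\lambda_j$ and $n-\lambda_j$. Thus $U\simeq M_L$, and we regard $M$ as a lattice in $U$. Let $G_0$, $R_i$, $\omega$, $V_i$ be as in Proposition 2.1.

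*Step 2. The abelian scheme.* Put
$$C=\{(z_i)\in\langle\zeta\rangle^n;\ \textstyle\prod z_i=1\},\qquad G=C\rtimes(G_0\times\Delta).$$
Choose $\mathbf Z$-lattices in the $R_i^\vee$ whose sum is $G_0$-stable, and let $B_i$ be the tensor product of $B$ with the $i$-th of them. Then $G$ acts on $B_1\times_S\dots\times_SB_n$, covering the action of $\Delta$ on $S$. Here $z_i$ acts on $B_i$ through $O_{E'}$.

The lattice $V_i\otimes\mathbf Z[\zeta]$ is a Dieudonné lattice in the active part of $\mathcal D_s\otimes R_i$, and the sum of these lattices is $G$-stable. By Lemma 3.2, they are all preserved by an open subgroup of $\pi_1(S,s)$, which we may take to be $\Delta$-stable. We replace $(S,s)$ by the corresponding pointed cover. The action of $\Delta$ lifts and still fixes $s$. By Proposition 4.1 (ii), the lines $U_\tau$ do not change.

Our lattices now extend to locally constant Dieudonné crystals on $S$. Over a smooth $k$-scheme, the Dieudonné functor is an anti-equivalence between $p$-divisible groups and Dieudonné crystals ([J]). We may therefore modify each $B_i$ by a quasi-isogeny of $p$-power degree to obtain an abelian scheme $A_i$ with Dieudonné crystal
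$$\mathcal V_i=\mathcal V_i^{\rm act}\oplus\bigoplus_w\mathcal V_{i,w}.\tag{6.1}$$
Here $\mathcal V_i^{\rm act}$ is locally constant with fibre $V_i\otimes\mathbf Z[\zeta]$. The index $w$ runs through the passive primes of $K$, and $\mathcal V_{i,w}$ is the same as for $B_i$.

By (3.2), applied to crystals of homomorphisms, $G$ acts by automorphisms on the smooth projective variety $A=A_1\times_S\dots\times_SA_n$.

*Step 3. The equivariant cohomology.* Let $\pi_i$ be the endomorphism of $A$ which replaces the $i$-th coordinate by zero. Put
$$\varepsilon=\prod_i(1-\pi_i^*).$$
This is an idempotent acting on any functorial complex which computes $R\Gamma_{\rm cris}(A/W)$, for instance the Godement complex of $W\Omega_A^\bullet$. It commutes with $G$ and $F$.

The relative cohomology of $A$ over $S$ is $\bigwedge^*(\bigoplus_i\mathcal V_i)$ ([BBM], 2.5). On it, $\varepsilon$ projects onto the terms of positive degree in each $\mathcal V_i$. By the Leray spectral sequence, $\varepsilon R\Gamma_{\rm cris}(A/W)$ has no cohomology in degrees $<n$, and its cohomology in degree $n$ is $H^0(S,\bigotimes_i\mathcal V_i)$. Consequently
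$$H^n_G(A)=M'\oplus(1-\varepsilon)H^n_G(A),\qquad M'=H^0\big(S,\textstyle\bigotimes_i\mathcal V_i\big)^G.\tag{6.2}$$

We claim that
$$M'_L=\mathcal W(A)^G,\qquad(1-\varepsilon)H^n_G(A)_L=P^n(A)^G.\tag{6.3}$$
Both $G$ and $\varepsilon$ respect the decomposition in Proposition 4.1 (i).

On the part of $\bigwedge^n(\mathcal D_\tau\otimes R)$ of multidegree $(j_1,\dots,j_n)$, the group $C$ acts by $\prod_i\tau(z_i)^{j_i}$. This character is trivial only if all $j_i$ are congruent modulo $\ell$. Since $\ell>n$, they are then all equal to $1$. Thus $\varepsilon$ is the identity on $\mathcal W(A)^G$.

On the other hand, $C$ acts trivially on $\bigotimes_i(\mathcal D_{\tau_i}\otimes R_i)$ only if all $\tau_i$ agree on $\zeta$. In that case $\zeta\in E^1$ acts by $\tau_1(\zeta)^n\ne1$. Since $E^1$ fixes $P^n(A)$, it follows that $\varepsilon$ vanishes on $P^n(A)^G$. This proves (6.3).

By Proposition 2.1 (i), the invariants of $C\rtimes G_0$ in $\mathcal W(A)$ are the sum of the lines $\tilde U_{(\tau,\iota)}\otimes\omega$. Taking invariants under $\Delta$ gives
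$$M'_L=\bigoplus_{\tau:K\to L}U_\tau\otimes\omega\otimes\theta,\qquad\theta=\sum_\iota e_\iota^{\otimes n}.$$
The vector $\theta$ is fixed by $\sigma$ and is primitive in $(W\otimes\mathbf Z[\zeta])^{\otimes n}$.

By (6.1), the lattice $M'$ is the direct sum of its active part and one summand for each passive prime $w$. By (3.2) and Proposition 2.1 (iii), the active part is $M\otimes\omega\otimes\theta\simeq M$. The summand at $w$ has rank one, since $K_w=\mathbf Q_p$. It has slope $m$ by Proposition 4.1 (iii). Therefore
$$M'\simeq M\oplus T(m)^{2n+2}.\tag{6.4}$$

*Step 4. The Chern classes.* Consider the bundles $\mathcal F\otimes\mathcal L$ on $A$, where $\mathcal F$ comes from $S$ and $\mathcal L$ is hermitian. They are stable under tensor products, under pull-back by $G$, and under pull-back by the absolute Frobenius. The last operation multiplies ${\rm ch}_j$ by $p^j$. By a Vandermonde argument, the span of the components of their Chern characters is closed under products. It is therefore equal to $P^*(A)$.

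It follows that $P^*(A)^G$ is spanned by the components of the Chern characters of finitely many equivariant bundles $\bigoplus_{g\in G}g^*(\mathcal F\otimes\mathcal L)$.

Apply Lemma 5.2 to $A$ and $G$. Then pass to the fibre product $X_1$ of the full flag bundles of the vector bundles just chosen. Let $x_1,\dots,x_r$ be their Chern roots together with the class $y$ of Lemma 5.2, and let $P^*\subset H^*(X_1)_L$ be the $L$-algebra they generate. The flag bundle formula, Proposition 4.1 (i), (6.2) and (6.3) give
$$H^{2j}(X_1)_L=P^{2j}\quad(j<m),\qquad H^n(X_1)=M'\oplus J,\quad J_L=P^n.\tag{6.5}$$

Let $q$ be a power of $p$. Let $\Lambda_j\subset P^{2j}$ be the $W$-span of the monomials of degree $j$ in $x_1/q,\dots,x_r/q$. For large $q$ we have
$$H^{2j}(X_1)\subset\Lambda_j\quad(j<m),\qquad J\subset\Lambda_m.$$
The ring $H^*(X_1)[x_1/q,\dots,x_r/q]$ is then equal to $\Lambda_j$ in degree $2j<n$, and to $M'\oplus\Lambda_m$ in degree $n$. Since $F$ multiplies each generator of $\Lambda_j$ by $p^j$, we have $F\Lambda_j=p^j\Lambda_j$.

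We now apply Proposition 5.3 successively to $x_1,\dots,x_r$. We obtain a smooth projective variety $X$ of dimension $n+1$ such that, in degrees $\le n$,
$$H^*(X)=H^*(X_1)[x_1/q,\dots,x_r/q][y_1,\dots,y_r],$$
where the $y_i$ are polynomial variables with $Fy_i=py_i$. Hence
$$H^n(X)=M'\oplus\Lambda,\qquad F\Lambda=p^m\Lambda.$$
Because $k$ is algebraically closed, $\Lambda$ is a direct sum of copies of $T(m)$. By (6.4), $H^n(X)\simeq M\oplus T(m)^b$ for some $b$. Blowing up a point of $X$ increases $b$ by one, so every larger value also occurs. This completes the proof of Theorem A. $\square$

## References

[ABM] Antieau, B., Bhatt, B., Mathew, A.: Counterexamples to Hochschild–Kostant–Rosenberg in characteristic $p$. Forum Math. Sigma **9** (2021), e49.

[BBM] Berthelot, P., Breen, L., Messing, W.: Théorie de Dieudonné cristalline II. Lecture Notes in Math. **930**, Springer 1982.

[BO] Berthelot, P., Ogus, A.: Notes on crystalline cohomology. Princeton University Press 1978.

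[BW] Borel, A., Wallach, N.: Continuous cohomology, discrete subgroups, and representations of reductive groups. 2nd ed., Amer. Math. Soc. 2000.

[C] Crew, R.: $F$-isocrystals and $p$-adic representations. Proc. Sympos. Pure Math. **46**, Part 2 (1987), 111–138.

[D] Deligne, P.: Travaux de Shimura. Séminaire Bourbaki, exp. 389 (1971).

[vD] van Dobben de Bruyn, R.: The Hodge ring of varieties in positive characteristic. Algebra Number Theory **15** (2021), 729–745.

[F] Faltings, G.: Crystalline cohomology and $p$-adic Galois-representations. In: Algebraic analysis, geometry, and number theory, Johns Hopkins University Press 1989, 25–80.

[I] Illusie, L.: Complexe de de Rham–Witt et cohomologie cristalline. Ann. Sci. École Norm. Sup. **12** (1979), 501–661.

[J] de Jong, A. J.: Crystalline Dieudonné module theory via formal and rigid geometry. Publ. Math. IHÉS **82** (1995), 5–96.

[Ka] Katz, N.: Slope filtration of $F$-crystals. Astérisque **63** (1979), 113–164.

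[KM] Katz, N., Messing, W.: Some consequences of the Riemann hypothesis for varieties over finite fields. Invent. Math. **23** (1974), 73–77.

[KMP] Kim, W., Madapusi Pera, K.: 2-adic integral canonical models. Forum Math. Sigma **4** (2016), e28.

[Ki] Kisin, M.: Integral models for Shimura varieties of abelian type. J. Amer. Math. Soc. **23** (2010), 967–1012.

[KR] Kottwitz, R., Rapoport, M.: On the existence of $F$-crystals. Comment. Math. Helv. **78** (2003), 153–184.

[MP] Madapusi Pera, K.: Toroidal compactifications of integral models of Shimura varieties of Hodge type. Ann. Sci. École Norm. Sup. **52** (2019), 393–514.

[Ma] Manin, Yu. I.: The theory of commutative formal groups over fields of finite characteristic. Russian Math. Surveys **18** (1963), no. 6, 1–83.

[Og] Ogus, A.: A crystalline Torelli theorem for supersingular K3 surfaces. In: Arithmetic and geometry II, Progr. Math. **36** (1983), 361–394.

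[Oo] Oort, F.: Newton polygons and formal groups: conjectures by Manin and Grothendieck. Ann. of Math. **152** (2000), 183–206.

[Sc] Schreieder, S.: On the construction problem for Hodge numbers. Geom. Topol. **19** (2015), 295–342.

[Se] Serre, J.-P.: Sur la topologie des variétés algébriques en caractéristique $p$. Symposium internacional de topología algebraica, Mexico 1958, 24–53.

[T] Tate, J.: Classes d'isogénie des variétés abéliennes sur un corps fini (d'après T. Honda). Séminaire Bourbaki, exp. 352 (1968).

[V] Vasiu, A.: Manin problems for Shimura varieties of Hodge type. J. Ramanujan Math. Soc. **26** (2011), 31–84.

[W] Weil, A.: Abelian varieties and the Hodge ring. Collected Papers III, Springer 1979, 421–429.

[Z] Zarhin, Yu. G.: Abelian varieties over fields of finite characteristic. Cent. Eur. J. Math. **12** (2014), 659–674.
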